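\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[equation]{Definition}
\newtheorem{rmk}[equation]{Remark}

\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}\newcommand{\F}{\mathbb F}\newcommand{\bP}{\mathbb P}
\newcommand{\cB}{\mathcal B}\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\cI}{\mathcal I}\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}\newcommand{\cR}{\mathcal R}\newcommand{\cS}{\mathcal S}
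\newcommand{\cW}{\mathcal W}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}\newcommand{\fc}{\mathfrak c}
\newcommand{\ff}{\mathfrak f}\newcommand{\fp}{\mathfrak p}\newcommand{\fq}{\mathfrak q}
\newcommand{\fS}{\mathfrak S}
\newcommand{\gd}{\delta}\newcommand{\vep}{\varepsilon}\newcommand{\bo}{\mathbf 1}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}
\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\Nm}{N}

\begin{document}

\title[Fundamental Reciprocal Geodesics]{Fundamental Reciprocal Geodesics\\ at Every Height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an asymptotic formula, with a power saving, for the number of fundamental reciprocal geodesics on the modular surface whose partial quotients are at most $A$. It holds uniformly for $3\le A\le\infty$, and shows that about $80\%$ of the reciprocal geodesics under any such bound are fundamental. We also show that there are infinitely many for $A=2$, the least possible value. The method combines a spectral gap which is uniform in $A$ with bilinear forms and a square sieve in the Gaussian integers.
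\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

By Duke's theorem, the closed geodesics of a large fundamental discriminant, taken together, spread evenly over the modular surface. Einsiedler, Lindenstrauss, Michel and Venkatesh \cite{ELMV} asked whether infinitely many individual ones can nevertheless avoid the cusp. The first candidates were Markov's geodesics, which lie as low as possible and are reciprocal, but nobody knows how to sieve their discriminants. Bourgain and Kontorovich answered the question in \cite{BK2}, and showed in \cite{BK3} that the examples can also be taken reciprocal. Their geodesics are confined to a compact set which is large and unspecified, and their count misses the expected order by a small power. In this paper we specify the compact set and obtain the asymptotic.

\subsection{Statement of the Main Theorem}\

Closed geodesics are oriented and primitive. They correspond to primitive hyperbolic conjugacy classes in $\PSL_2(\Z)$. They also correspond to periodic sequences $(a_n)_{n\in\Z}$ of positive integers, taken up to even shifts (see \cite{Series}). If $2\ell$ is the least even period, the class is that of
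\[
g_{a_1}g_{a_2}\cdots g_{a_{2\ell}},\qquad g_a:=\mat a110,
\]
and the {\bf trace} of the geodesic is the trace of this matrix.

\begin{Def}
The {\bf height} of a closed geodesic is $\max a_n$. A family of closed geodesics is low-lying, that is, contained in a compact set, exactly when its heights are bounded. A geodesic has {\bf odd period} if the least period of $(a_n)$ is odd.
\end{Def}

\begin{Def}
The discriminant $D$ of the class of $\smat abcd$ is that of the primitive integral form proportional to $cx^2+(d-a)xy-by^2$. Write $D=f^2D_0$, where $D_0$ is the discriminant of $\Q(\sqrt D)$. We call $f\ge1$ the {\bf conductor}, and the geodesic is {\bf fundamental} if $f=1$.
\end{Def}

\begin{Def}
A closed geodesic is {\bf reciprocal} if reversing its orientation gives the same geodesic.
\end{Def}

For $2\le A\le\infty$, let $\cR_A(X)$ be the number of reciprocal geodesics of height at most $A$ and trace less than $X$. Let $\cF_A(X)$ be the number of these which are fundamental. Sarnak \cite[Thm.~2]{Sarnak} proved that
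\begin{equation}\label{eq:Sarnak}
\cR_\infty(X)\ \sim\ \tfrac38X.
\end{equation}
The best previous result on $\cF_A$ known to us is the following.

\begin{thm}[Bourgain--Kontorovich \cite{BK3}]\label{thm:BK}
For each $\eta>0$ there is an $A=A(\eta)<\infty$ with $\cF_A(X)\gg_\eta X^{1-\eta}$.
\end{thm}

Let $\gd_A$ be the Hausdorff dimension of the set of irrationals in $[0,1]$ with all partial quotients at most $A$. It increases with $A$, and by \cite{JP,Hen96,Hen92},
\begin{equation}\label{eq:dim}
\gd_2=0.5312\ldots,\qquad \gd_3=0.7056\ldots,\qquad \gd_A=1-\frac{6+o(1)}{\pi^2A},\qquad\gd_\infty=1.
\end{equation}
Put
\[
\fS\ :=\ \frac{17}{18}\prod_{p\equiv1(4)}\left(1-\frac4{(p+1)^2}\right)\ \approx\ 0.8.
\]

\begin{thm}[Main Theorem]\label{thm:1}
There are an absolute $\theta>0$ and constants $c_A>0$, with $c_A\to c_\infty=3/8$ as $A\to\infty$, such that for all $3\le A\le\infty$ and $X\ge1$,
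\begin{align*}
\cR_A(X)\ &=\ c_AX^{\gd_A}+O(X^{\gd_A-\theta}),\\
\cF_A(X)\ &=\ \fS\,c_AX^{\gd_A}+O(X^{\gd_A-\theta}).
\end{align*}
The implied constants are absolute. The first formula also holds for $A=2$.
\end{thm}

By \eqref{eq:dim}, the least admissible $A(\eta)$ in Theorem \ref{thm:BK} is therefore asymptotic to $6/(\pi^2\eta)$. Since $A$ may vary with $X$, we can also read off the height at which the loss of $X^\eta$ disappears.

\begin{cor}
For $A=A(X)$, we have $\cF_A(X)\gg X$ if and only if $A\gg\log X$. If $A\sim\lambda\log X$ with $\lambda>0$ fixed, then
\[
\cF_A(X)\ \sim\ \tfrac38\,\fS\,e^{-6/(\pi^2\lambda)}\,X.
\]
\end{cor}

There is only one closed geodesic of height $1$, so the remaining case is $A=2$. Here we count the geodesics which have one more symmetry.

\begin{thm}\label{thm:2}
For each $2\le A<\infty$ there is a $c_A'>0$ such that the number of fundamental reciprocal geodesics of odd period, height at most $A$ and trace less than $X$ is
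\[
c'_AX^{\gd_A/2}+O_A(X^{\gd_A/2-\theta}).
\]
In particular, infinitely many fundamental reciprocal geodesics have all their partial quotients in $\{1,2\}$.
\end{thm}

For the full set of reciprocal geodesics with $A=2$, we can sieve out all primes except those in one window.

\begin{thm}\label{thm:3}
The number of geodesics counted by $\cR_2(X)$ whose conductor has no prime factor outside $[X^{0.26},X^{0.37}]$ is $\fS\,c_2X^{\gd_2}+O(X^{\gd_2-\theta})$.
\end{thm}

\begin{rmk}
Thus $X^{\gd_2/2}\ll\cF_2(X)\le(\fS+o(1))\cR_2(X)$. We expect the upper bound to be the truth, but we do not prove it; see Remark \ref{rmk:barrier}. Our results say nothing about Markov geodesics.
\end{rmk}

\subsection{Ingredients}\

Let $\cG_A\subset\GL_2(\Z)$ be the free monoid generated by the $g_a$ with $a\le A$. We call its elements words. Reciprocal geodesics come from the matrices $ww^T$, and those of odd period from the matrices $wg_aw^T$. To treat both at once, let $B$ be either $I$ or some $g_a$, and write
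\begin{equation}\label{eq:PQR}
wBw^T=\mat PQQR,\qquad \ff_B(w):=P+R,\qquad \fc(w):=\gcd(P-R,Q).
\end{equation}
The set to be sifted is
\[
\cB\ :=\ \{w\in\cG_A:\ \ff_B(w)<X\}.
\]
The discriminant attached to \eqref{eq:PQR} is $D=x^2+4y^2$, where $x=(P-R)/\fc$ and $y=Q/\fc$. We call a prime {\bf bad} for $w$ if it divides the conductor of $D$. Explicitly,
\begin{equation}\label{eq:bad}
\text{an odd $p$ is bad}\iff p^2\mid x^2+4y^2,\qquad\quad 2\text{ is bad}\iff 4\mid x.
\end{equation}
When $B=I$, the empty word has $\fc=0$, and we ignore it in all statements about bad primes.

The quadratic form of $B$ factors over $\Z[i]$ as $zBz^T=(zv_1)(zv_2)$, where
\[
v_1,v_2=\binom1{i},\binom1{-i}\quad\text{if }B=I,\qquad\quad v_1,v_2=\binom10,\binom a2\quad\text{if }B=g_a.
\]
Put $u_1(w):=(1,i)wv_1$ and $u_2(w):=(1,i)wv_2$.

\begin{lem}\label{lem:factor}
If an odd prime $p$ is bad for $w$, then $p\equiv1(4)$, and there is a Gaussian prime $\fp$ of norm $p$ whose square divides $u_1(w)$ or $u_2(w)$.
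\end{lem}
\begin{proof}
We have $u_1u_2=P-R+2iQ=\fc\,(x+2iy)$, and $p\nmid x+2iy$. So $p$ splits, and $\fp^2\mid u_1u_2$ for some $\fp\mid p$. Since $|\det(v_1,v_2)|=2$, the prime $\fp$ cannot divide both factors.
\end{proof}

The problem is thus to control factorizations $u=k\fq^2$ of a \emph{linear} form $u$ in the entries of $w$. There are three steps.

First, we prove a congruence counting theorem for $\cG_A$ whose error term is uniform in both $A$ and the modulus (Theorem \ref{thm:count}). With a trivial bound for large $\fq$, this gives the Main Theorem for all large $A$.

Second, to reach $A=3$, we cut $w$ into two long words with a short one in between. The divisor bound shows that the long words collide rarely, on average over any family of at most about $X^{\gd_A/2}$ moduli. The short word then supplies a small power saving. When $\fq$ is small we use the moduli $\fq^2$. When $\fq$ is large we switch to the moduli $k$, and detect that $u/k$ is a square with quadratic characters.

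Third, when $B=g_a$, the vectors $v_1,v_2$ are real, and a lattice argument needs only $\gd_A>1/2$.

\begin{rmk}
Placing a short expanding factor in the middle of a bilinear form is an idea of Bourgain and Kontorovich \cite{BK2,BK3}. They use it for small moduli only, and treat large moduli by extending a sum to all of $\SL_2(\Z)$, which forces $\gd_A$ to be near $1$. Here it acts at every modulus, and no sum is extended. Our collision count is the one behind Gallagher's larger sieve \cite{Gal}, and the square sieve is Heath-Brown's \cite{HB}.

Congruence counting for a fixed $A$, with a polynomial loss in the modulus, is due to Magee--Oh--Winter and Bourgain--Kontorovich--Magee \cite{MOW}, following Bourgain--Gamburd--Sarnak \cite{BGS}. Our treatment of large frequencies follows Dolgopyat \cite{Dol} and Baladi--Vall\'ee \cite{BV}. Without congruences, estimates uniform in large $A$ were obtained for rational numbers by Hensley \cite{Hen91} and Cesaratto--Vall\'ee \cite{CV}.
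\end{rmk}

\begin{rmk}
In the full modular group, the distribution of conductors was studied by Maucourant \cite{Mau}. For prime and square-free values of $\ff_I$ on that group, see Friedlander--Iwaniec \cite{FI}, Shparlinski--Xiao \cite{SX}, and the work of Sedunova discussed there. Basmajian and Suzzi Valli \cite{BS} count low-lying reciprocal geodesics by word length, with no condition on the discriminant.
\end{rmk}

\subsection{Organization}\

The local densities and the counting theorem are in \S\ref{sec:prelim}. In \S\ref{sec:setup} we state the Sieving Theorem and split the sifted count into a main term and an error term, which are treated in \S\ref{sec:main} and \S\ref{sec:err}. The parameters are chosen in \S\ref{sec:pfSieve}, and we return to geodesics in \S\ref{sec:pfMain}.

\subsection{Notation}\

We write $\gd=\gd_A$, $\|w\|^2=\ff_I(w)$, and $\Nm k=|k|^2$ for $k\in\Z[i]$. The length of a word $w$ is $|w|$, and its transpose $w^T$ is the reversed word. The principal congruence subgroup of level $q$ in $\SL_2(\Z)$ is $\Gamma(q)$. The letter $C$ denotes an absolute constant, not always the same. Implied constants may depend on $B$ and on an arbitrarily small $\vep>0$. They do \emph{not} depend on $A$ unless this is indicated.

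\section{Preliminaries}\label{sec:prelim}

The later sections use only \S\ref{sec:local}, the opening paragraph of \S\ref{sec:words}, Theorem \ref{thm:count} and its consequences \eqref{eq:coeff} and \eqref{eq:cong}.

\subsection{Local Estimates}\label{sec:local}\

The conditions \eqref{eq:bad} make sense for almost every $w\in\SL_2(\Z_p)$. Let $\beta(p)$ be the Haar probability that $p$ is bad, and extend $\beta$ multiplicatively to square-free integers.

Adding $n$ times the first row of $w$ to the second replaces $Q$ by $Q+nP$. So, given a first row for which $P$ is a unit, $Q$ is uniform in $\Z_p$. Since $PR-Q^2=\pm1$, the entry $P$ is a unit whenever $p\mid Q$. It follows that for every $e\ge1$,
\begin{equation}\label{eq:content}
\text{the condition $e\mid\fc(w)$ has density at most $1/e$ in $\SL_2(\Z/e)$.}
\end{equation}

\begin{lem}\label{lem:beta}
We have $\beta(p)=4/(p+1)^2$ for $p\equiv1(4)$, and $\beta(p)=0$ for $p\equiv3(4)$. Moreover,
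\[
\beta(2)=\begin{cases}1/18,&\text{if }B=I,\\ 0,&\text{if $B=g_a$ with $a$ odd,}\\ 1/3,&\text{if $B=g_a$ with $a$ even.}\end{cases}
\]
\end{lem}
\begin{proof}
The case $p\equiv3(4)$ is clear. For $p\equiv1(4)$, fix $i\in\Z_p$. The matrix
\[
\mat{m_1}{m_2}{m_3}{m_4}:=\mat1i1{-i}\,w\,(v_1,v_2)
\]
is uniformly distributed among those with a certain unit determinant. Since $m_1m_2$ and $m_3m_4$ equal $P-R\pm2iQ$, we have $\ord D=|\ord(m_1m_2)-\ord(m_3m_4)|$. At least one of $m_1m_4$ and $m_2m_3$ is a unit. So $p$ is bad exactly when one of the two disjoint events
\[
|\ord m_1-\ord m_4|\ge2,\qquad |\ord m_2-\ord m_3|\ge2
\]
occurs. There are $p^{3n}(1-p^{-2})$ matrices modulo $p^n$, and each pair $(m_1,m_4)$ with $p\mid m_1m_4$ occurs in $p^n(1-p^{-1})$ of them. The first event therefore has probability
\[
\frac p{p+1}\cdot2\sum_{j\ge0}\Big(1-\frac1p\Big)p^{-j}p^{-j-2}=\frac2{(p+1)^2},
\]
and so does the second.

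Let $p=2$ and $B=I$. If $Q$ is odd, then $PR=1+Q^2\equiv2(4)$, so $P-R$ is odd and $2$ is not bad. This covers the case of even $P$. With probability $2/3$, the entry $P$ is odd. It is then uniform in $1+4\Z_2$, being the norm of a uniform unit of $\Z_2[i]$, and $Q$ is uniform in $\Z_2$ and independent of $P$. Now
\[
P-R=(P^2-1-Q^2)/P,
\]
and $2$ is bad exactly when $\ord(P-R)\ge\ord Q+2$. This fails if $\ord Q=1$. Given $4\mid Q$, the pair $\big((P^2-1-Q^2)/8,\,Q/4\big)$ is uniform in $\Z_2^2$. Then $2$ is bad when the first coordinate has strictly larger order, which has probability $1/3$. Thus $\beta(2)=\frac23\cdot\frac14\cdot\frac13$.

Let $p=2$ and $B=g_a$. If $2$ is bad, then $P\equiv R\ (4)$, and $PR+1=Q^2$ forces $P$ and $R$ to be even. This is impossible for odd $a$, since the form $az_1^2+2z_1z_2$ then takes odd values. For even $a$, half of this form is nonzero at exactly one of the three nonzero vectors of $\F_2^2$. Here $Q$ is odd, so $2$ is bad exactly when $P/2\equiv R/2\ (2)$, that is, when the rows of $w$ reduce to the other two vectors. This has probability $2/6$.
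\end{proof}

\subsection{Words and Transfer Operators}\label{sec:words}\

For $w=(w_{jk})\in\cG_A$, let $\br w:=w_{11}$, which is its largest entry. Put $x_w:=w_{21}/w_{11}$ and $y_w:=w_{12}/w_{11}$. For $x\in[0,1]$, define $j(w,x)$ and $T_wx$ by
\[
w\binom1x=j(w,x)\binom1{T_wx}.
\]
Then $j(w,x)=\br w(1+y_wx)$, $|T_w'|=j(w,\cdot)^{-2}$, $x_w=T_w0$ and $y_w=T_{w^T}0$. Two intervals $T_w[0,1]$ and $T_{w'}[0,1]$ have disjoint interiors unless one word is a prefix of the other. We also have
\begin{equation}\label{eq:mult}
\br w\br{w'}\le\br{ww'}\le2\br w\br{w'},\qquad \br w^2\ge2^{|w|-1}.
\end{equation}

A {\bf congruence representation} is a finite-dimensional unitary representation $(\pi,V)$ of $\GL_2(\Z)$ which is trivial on some $\Gamma(q)$. For $\Re s>1/2$, define an operator on $C^1([0,1],V)$ by
\[
\cL_sF(x):=\sum_{a\le A}(a+x)^{-2s}\pi(g_a)^{-1}F\Big(\frac1{a+x}\Big).
\]
Its iterates are $\cL_s^nF(x)=\sum_{|w|=n}j(w,x)^{-2s}\pi(w)^{-1}F(T_wx)$. By \eqref{eq:mult},
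\begin{equation}\label{eq:crude}
\sum_{|w|=n}\br w^{-1.04}\le\zeta(1.04)^n,\qquad\text{so}\qquad\|\cL_s^n\|_{C^1}\ll(1+|s|)C^n\quad\text{for }\Re s\ge0.52.
\end{equation}

We quote two standard facts. The first is the Ruelle--Perron--Frobenius theorem for trivial $\pi$ (see \cite{Hen92,BV,CV}). The operator $\cL_\gd$ has $1$ as a simple eigenvalue, and the rest of its spectrum lies in a disc of radius less than $1$. The spectral projection is $F\mapsto h\int F\,d\nu$, with $h>0$ and $\nu$ a positive measure.

The second is Selberg's theorem \cite{Sel}, in the form of property $(\tau)$ (see \cite[Ch.~4]{Lub}). Let $\Gamma'$ be the commutator subgroup of $\SL_2(\Z)$. It is a congruence subgroup, normal of index $24$ in $\GL_2(\Z)$. Fix a finite set of generators of $\Gamma'$. Then there is an $\epsilon_0>0$ such that, in any congruence representation without nonzero $\Gamma'$-fixed vectors, every unit vector is moved at least $\epsilon_0$ by some generator.

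Normalize $h(0)=1$. As $h$ is proportional to $\lim\cL_\gd^n1$, we have $|h'/h|\le2$. The weights $p_w(x):=j(w,x)^{-2\gd}h(T_wx)/h(x)$ therefore satisfy, uniformly in $A$,
\begin{equation}\label{eq:pw}
\sum_{|w|=n}p_w(x)=1,\qquad p_w(x)\asymp\br w^{-2\gd},\qquad|p_w'|\le6p_w.
\end{equation}

\begin{lem}\label{lem:reg}
Let $\cI$ be an interval of length $r\ge2^{1-n}$. The sum of $\br w^{-2\gd}$ over the words of length $n$ for which $T_w[0,1]$ meets $\cI$ is $O(r^\gd)$.
\end{lem}
\begin{proof}
By \eqref{eq:pw} we may assume $r<1$. Group the words by their shortest prefix $w'$ with $\br{w'}^2\ge1/r$. By \eqref{eq:mult} and \eqref{eq:pw}, each group contributes $O(\br{w'}^{-2\gd})$. The intervals $T_{w'}[0,1]$ meet $\cI$, have disjoint interiors, and have length $\asymp\br{w'}^{-2}\le r$. Hence $\sum\br{w'}^{-2}\ll r$, which settles $A=\infty$. For finite $A$ we have $\br{w'}\le2Ar^{-1/2}$, and $A^{1-\gd}\ll1$ by \eqref{eq:dim}. So $\br{w'}^{2-2\gd}\ll r^{\gd-1}$, and the claim follows.
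\end{proof}

\subsection{Spectral Estimates}\

\begin{prop}\label{prop:res}
There is an absolute $\epsilon_1\in(0,1/100)$ such that, for $2\le A\le\infty$ and every irreducible congruence representation $\pi$, the following holds. The resolvent $(1-\cL_s)^{-1}$ is holomorphic for $|\Re s-\gd|\le\epsilon_1$, except for a simple pole at $s=\gd$ when $\pi$ is trivial. The residue is a positive multiple of $F\mapsto h\int F\,d\nu$, and is continuous in $A$ at $A=\infty$. In this strip,
\[
\|(1-\cL_s)^{-1}\|_{C^1}\ll(1+|s|)^2\qquad\text{for }|s-\gd|\ge\epsilon_1,
\]
with an absolute implied constant.
\end{prop}
\begin{proof}
For real $t$, put $\cN:=h^{-1}\cL_{\gd+it}\,h$, so that
\[
\cN^nF(x)=\sum_{|w|=n}p_w(x)\,j(w,x)^{-2it}\pi(w)^{-1}F(T_wx).
\]
Let $\tau:=6+2|t|$ and $\|F\|_t:=\max(\|F\|_\infty,\|F'\|_\infty/2\tau)$. Differentiating, and using \eqref{eq:mult} and \eqref{eq:pw}, we obtain
\begin{equation}\label{eq:LY}
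\|\cN^nF\|_t\le\max\Big(\|F\|_\infty,\ \tfrac12\|F\|_\infty+2^{1-n}\|F\|_t\Big).
\end{equation}
In particular $\|\cN^n\|_t\le1$ for $n\ge2$. In Steps 1 and 2 we assume $\|F\|_t\le1$.

\emph{Step 1: large $t$.} Take $n=\lceil2\log_2\tau\rceil+1$ and $G=\cN^nF$. Expand $\int_0^1|G|^2$ as a sum over pairs $w,w'$. Each term is an oscillatory integral. Its amplitude has $C^1$ norm $\ll(\br w\br{w'})^{-2\gd}$, and its phase has derivative
\[
-2t\,\frac{y_w-y_{w'}}{(1+y_wx)(1+y_{w'}x)}.
\]
Integrate by parts, and apply Lemma \ref{lem:reg} to the reversed words in dyadic ranges of $|y_w-y_{w'}|$. This gives
\[
\int_0^1|G|^2\ll\sum_{w,w'}(\br w\br{w'})^{-2\gd}\min\Big(1,\frac1{\tau|y_w-y_{w'}|}\Big)\ll\tau^{-\gd}\log\tau.
\]
Cut $[0,1]$ into intervals $\cI$ of length $r\asymp\tau^{-1.01}$. Since $\|G\|_t\le1$, we have $\sup_\cI|G|^2\le r^{-1}\int_\cI|G|^2+O(r\tau)$. By Cauchy--Schwarz, Lemma \ref{lem:reg} and $\gd>0.53$,
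\[
|\cN^nG(x)|^2\le\sum_{|w|=n}p_w(x)|G(T_wx)|^2\ll r^{\gd-1}\tau^{-\gd}\log\tau+r\tau\ll\tau^{-1/100}.
\]
Now \eqref{eq:LY} gives $\|\cN^{3n}\|_t\le\tau^{-1/300}$ once $|t|\ge t_0$, where $t_0$ is absolute. As $n\ll\log\tau$, iterating yields an absolute $\rho<1$ with
\begin{equation}\label{eq:line}
\|\cL_{\gd+it}^m\|_{C^1}\ll\tau^2\rho^m\qquad(m\ge0).
\end{equation}

\emph{Step 2: $|t|\le t_0$, and $\pi$ has no $\Gamma'$-fixed vector.} Let $n$ be a large absolute constant and $\kappa=16^{-n}$. Suppose that $G:=\cN^{n+2}F(x)$ has $|G|\ge1-\kappa$ for some $x$. Write $G=\sum p_w(x)f_w$ with $f_w=j(w,x)^{-2it}\pi(w)^{-1}F(T_wx)$. Then
\[
\sum p_w(x)|f_w-G|^2\le1-|G|^2\le2\kappa.
\]
Take $w=g_1^n\sigma$ with $\sigma\in\{g_1g_1,\,g_1g_2,\,g_2g_1\}$. Since $p_w\gg4^{-n}$, we get $|f_w-G|\ll2^{-n}$. Also $F(T_wx)$ is independent of $\sigma$ up to $O(2^{-n})$. So there are a vector $f$ and scalars $\zeta_\sigma$ of modulus one with
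\[
\pi(\sigma)G=\zeta_\sigma f+O(2^{-n}).
\]
Thus, up to $O(2^{-n})$, the vector $G$ is an eigenvector of both
\[
(g_1g_1)^{-1}g_1g_2=\smat1011\qquad\text{and}\qquad(g_1g_1)^{-1}g_2g_1=\smat1011^{-1}\smat1101\smat1011.
\]
These two matrices generate $\SL_2(\Z)$. Each generator of $\Gamma'$ is a fixed product of commutators of words in them, and so moves $G$ by $O(2^{-n})$. For $n$ large this contradicts Selberg's theorem. Hence $\|\cN^{n+2}F\|_\infty\le1-\kappa$, and \eqref{eq:LY} gives $\|\cN^{n+4}\|_t\le1-\kappa/2$. So \eqref{eq:line} holds here too, after increasing $\rho$.

\emph{Step 3: leaving the line.} Suppose that $|t|\ge t_0+1$, or that $\pi$ has no $\Gamma'$-fixed vector. Consider the two half-discs of radius $1/100$ about $\gd+it$ on either side of the line $\Re s=\gd$. The function $\log\|\cL_s^m\|_{C^1}$ is subharmonic. It is bounded by \eqref{eq:line} on the diameter and by \eqref{eq:crude} on the arcs. The harmonic measure of each arc tends to $0$ as one approaches the center. So there are absolute $\epsilon_1>0$ and $\rho_1<1$ with
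\[
\|\cL_{\sigma+it}^m\|_{C^1}\ll\tau^2\rho_1^m\qquad\text{for }|\sigma-\gd|\le\epsilon_1.
\]
Summing over $m$ proves the proposition in these cases.

\emph{Step 4: the remaining cases.} Now $|t|\le t_0+1$, and $\pi$ is one of the finitely many irreducible representations of $\GL_2(\Z)/\Gamma'$. We claim that $1-\cN$ is invertible unless $t=0$ and $\pi$ is trivial. By \eqref{eq:LY} and Hennion's theorem \cite{Hennion}, the essential spectral radius of $\cN$ is less than $1$. So it suffices to consider a solution $F\ne0$ of $\cN F=F$. If $|F|$ is largest at $x_0$, then strict convexity forces
\begin{equation}\label{eq:rigid}
F(T_wx_0)=j(w,x_0)^{2it}\pi(w)F(x_0)\qquad\text{for all }w\in\cG_A.
\end{equation}
Compare $w=g_a^m$ with $w=g_a^{m+1}$ and let $m\to\infty$. If $\lambda_a$ is the larger eigenvalue of $g_a$, we find that $\lambda_a^{-2it}$ is an eigenvalue of $\pi(g_a)$, hence a root of unity. Since $\lambda_1=(1+\sqrt5)/2$ and $\lambda_2=1+\sqrt2$ are multiplicatively independent, $t=0$. Next take $w=g_1^{24m}\sigma$ in \eqref{eq:rigid} and let $m\to\infty$. This shows that $\pi(\sigma)F(x_0)$ does not depend on $\sigma\in\cG_2$. As $g_1$ and $g_2$ generate $\GL_2(\Z)$, the representation is trivial, which proves the claim.

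The operator $\cL_{\gd_A+z}$ is holomorphic in $z$. It is jointly norm-continuous in $(A,z)$, where $A$ ranges over the compact space $\{2,3,\dots,\infty\}$. For trivial $\pi$ and small $z$, perturbation theory gives a simple eigenvalue $\lambda(A,z)$ near $1$, with the rest of the spectrum bounded away from $1$. By \eqref{eq:mult}, $\lambda(A,z)\le2^{-z}$ for small $z>0$, so $\partial_z\lambda(A,0)\le-\log2$. Hence $z(1-\cL_{\gd_A+z})^{-1}$ is holomorphic in $z$ and jointly continuous near $z=0$, with the stated value there. Compactness now finishes the proof, after decreasing $\epsilon_1$.
\end{proof}

\begin{thm}\label{thm:count}
There is an absolute $\Theta\in(0,1/2)$ such that, for $2\le A\le\infty$ and $X\ge1$,
\begin{equation}\label{eq:count}
|\cB|=c_{A,B}X^\gd+O(X^{\gd-\Theta}).
\end{equation}
Here $c_{A,B}>0$, and $c_{A,B}\to c_{\infty,B}$ as $A\to\infty$. For every congruence representation $\pi$ without nonzero fixed vectors, we have in operator norm
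\begin{equation}\label{eq:gap}
\Big\|\sum_{w\in\cB}\pi(w)\Big\|\ll X^{\gd-\Theta}.
\end{equation}
The implied constants depend only on $B$.
\end{thm}
\begin{proof}
We may assume that $X$ is large and $\pi$ is irreducible, and we allow $\pi$ to be trivial. Put $b(y):=(1,y)B(1,y)^T$, which is $\asymp1$ on $[0,1]$. The second row of $w$ is $x_w$ times the first, plus $(0,\pm1/\br w)$. Hence $\ff_B(w)=\br w^2(1+x_w^2)b(y_w)+O(1)$.

Let $n\ge1$ and $\Delta=2^{-n}$. By \eqref{eq:crude}, only $O(C^nX^{0.52})$ words in $\cB$ are shorter than $n$. Any other word $w$ has a suffix $\omega$ of length $n$, and $|y_w-y_\omega|\le2\Delta$. Therefore
\[
\ff_B(w)=\ff^*(w)(1+O(\Delta)),\qquad\text{where}\quad\ff^*(w):=\br w^2(1+x_w^2)\,b(y_\omega).
\]
Let $f$ be a unit vector, with $f=1$ for trivial $\pi$, and put $F_s(x)=(1+x^2)^{-s}f$. For $\Re s>\gd$,
\[
\sum_{|w|\ge n}\frac{\pi(w)^{-1}f}{\ff^*(w)^s}=\sum_{|\omega|=n}\br\omega^{-2s}b(y_\omega)^{-s}\,\pi(\omega)^{-1}\big[(1-\cL_s)^{-1}F_s\big](x_\omega).
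\]
By Proposition \ref{prop:res} and \eqref{eq:crude}, this continues to $|\Re s-\gd|\le\epsilon_1$, and is $O(C^n(1+|s|)^3)$ there for $|s-\gd|\ge\epsilon_1$. Its residue $r_n$ at $s=\gd$ vanishes unless $\pi$ is trivial. In that case
\[
r_n=\varrho_A\sum_{|\omega|=n}p_\omega(0)\,b(y_\omega)^{-\gd},
\]
where $\varrho_A>0$ is continuous in $A$. Since $\sum_ap_{g_a\omega}=p_\omega$, we have $r_{n+1}-r_n\ll\Delta$. So $r_n=r_\infty+O(\Delta)$ uniformly in $A$, and for trivial $\pi$ the limit $r_\infty$ is positive and continuous in $A$.

Choose a smooth decreasing $\Phi$, equal to $1$ on $[0,1]$ and to $0$ beyond $1+\Delta$, whose Mellin transform is $O(\Delta^{-4}|s|^{-5})$ in our strip. Mellin inversion and a shift of contour to $\Re s=\gd-\epsilon_1$ give
\[
\sum_{|w|\ge n}\Phi\Big(\frac{\ff^*(w)}X\Big)\pi(w)^{-1}f=\frac{r_\infty}\gd X^\gd+O\big(\Delta X^\gd+C^nX^{\gd-\epsilon_1}\big).
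\]
Apply this with trivial $\pi$ at the points $X(1\pm O(\Delta))$. It shows that the number of $w$ with $\ff^*(w)=X(1+O(\Delta))$ is within the error term. So for any $\pi$ we may replace the left side by $\sum_{w\in\cB}\pi(w)^{-1}f$. Taking $n$ to be about a small absolute multiple of $\log X$ gives \eqref{eq:count}, and the adjoint of \eqref{eq:gap}.
\end{proof}

Let $G_q:=\GL_2(\Z)/\Gamma(q)$, a group of order at most $2q^3$. Let $\pi_q$ be the right regular representation on the functions of mean zero in $\ell^2(G_q)$; it has no nonzero fixed vector. If $\phi$ is such a function and $|\phi|\le1$, then
\begin{equation}\label{eq:coeff}
\phi(w)=\br{\pi_q(w)\phi,\psi_q},\qquad\|\phi\|\ll q^{3/2},\qquad\|\psi_q\|\le1,
\end{equation}
where $\psi_q$ is the projection of the point mass at the identity. By \eqref{eq:gap}, every $E\subset G_q$ therefore satisfies
\begin{equation}\label{eq:cong}
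\#\{w\in\cB:\ w\Gamma(q)\in E\}=\frac{|E|}{|G_q|}\,|\cB|+O(q^2X^{\gd-\Theta}).
\end{equation}

\section{Construction of $\Pi$ and the Sieving Theorem}\label{sec:setup}

\subsection{Construction of the set $\Pi$}\label{sec:Pi}\

In this subsection $A$ is finite. Let $\Omega(Z):=\{w\in\cG_A:\|w\|^2<17A^2Z\}$. By \eqref{eq:count}, $|\Omega(Z)|\asymp_AZ^\gd$ for $Z\ge1$.

\begin{lem}\label{lem:cut}
If $Z_1,Z_2,Z_3\ge1$ and $Z_1Z_2Z_3\ge X$, then $\cB\subset\Omega(Z_1)\,\Omega(Z_2)\,\Omega(Z_3)$.
\end{lem}
\begin{proof}
A word $w\in\cB$ has $\br w^2<X$. Let $w_1$ be its shortest prefix with $\br{w_1}^2\ge Z_1$, or all of $w$ if there is none. Cut $w_2$ from the remainder in the same way, using $Z_2$, and let $w_3$ be what is left. By \eqref{eq:mult}, each piece has $\|w_j\|^2\le4\br{w_j}^2\le16A^2Z_j$.
\end{proof}

Fix $\eta:=1/500$ and put
\[
\Omega:=\Omega(X^{1/2-\eta}),\qquad\aleph:=\Omega(X^{2\eta}),\qquad\Pi:=\Omega\times\aleph\times\Omega.
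\]
Every $w\in\cB$ equals $\xi\fa\omega$ for some $(\xi,\fa,\omega)\in\Pi$, and
\begin{equation}\label{eq:sizes}
|\Pi|\asymp_AX^\gd,\qquad|\Omega|\gg_AX^{\gd/2-\eta}.
\end{equation}
We use $\Pi$ only for upper bounds, so the repetitions do no harm.

\subsection{The Sieving Theorem}\

For $\cW\subset\R$, let $\cS(\cW)$ be the number of $w\in\cB$ all of whose bad primes lie in $\cW$. Put $\fS_B:=\prod_p(1-\beta(p))$. By Lemma \ref{lem:beta}, $\fS_B>0$ and $\fS_I=\fS$.

\begin{thm}[The Sieving Theorem]\label{thm:sieve}
There is an absolute $\theta>0$ such that
\[
\cS(\cW)=\fS_B\,|\cB|+O(X^{\gd-\theta})
\]
in each of the following cases:
\begin{enumerate}
\item[(a)] $B=I$, $3\le A\le\infty$, and $\cW=\varnothing$;
\item[(b)] $B=I$, $A=2$, and $\cW=[X^{0.26},X^{0.37}]$;
\item[(c)] $B=g_a$ with $a\le A$, $2\le A<\infty$, and $\cW=\varnothing$.
\end{enumerate}
The implied constant is absolute in (a) and (b), and depends on $A$ in (c).
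\end{thm}

\subsection{The Decomposition}\

From now on $X$ is large and $Y:=X^{\Theta/10}$, so that $Y^2<X^{0.26}$. Let $\fb(w)$ be the product of the bad primes of $w$, and $\fb'(w)$ the product of those outside $\cW$. M\"obius inversion and the divisor bound give
\[
\bo_{\{\fb'(w)=1\}}=\sum_{d\le Y,\ d\mid\fb(w)}\mu(d)+O\big(X^\vep\bo_{\{\fb'(w)>Y\}}\big).
\]

The letter $\fq$ will always denote a Gaussian integer of odd square-free norm. Suppose that $\fb'(w)>Y$. Then $\fb'(w)$ has a prime factor above $Y$ or a divisor in $(Y,Y^2]$. Apply Lemma \ref{lem:factor} to the odd primes of that factor or divisor, and sort them between $u_1$ and $u_2$. We obtain a $\fq$ whose square divides $u_1(w)$ or $u_2(w)$, with
\begin{equation}\label{eq:qrange}
\Nm\fq\ge K_0:=(Y/2)^{1/2},\qquad\Nm\fq\notin\cW.
\end{equation}
Let $\cE$ be the number of $w\in\cB$ admitting such a $\fq$. Then
\begin{equation}\label{eq:decomp}
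\cS(\cW)=\cM+O(X^\vep\cE),\qquad\cM:=\sum_{d\le Y}\mu(d)\,\#\{w\in\cB:\ d\mid\fb(w)\}.
\end{equation}

\section{Main Term Analysis}\label{sec:main}

\begin{thm}\label{thm:M}
Uniformly for $2\le A\le\infty$, we have $\cM=\fS_B|\cB|+O(X^{\gd+\vep}/Y)$.
\end{thm}
\begin{proof}
Fix a square-free $d\le Y$. The condition $d\mid\fb(w)$ becomes a congruence once we fix the $d$-part of the content. For $e\mid d^\infty$, let $E(d,e)$ be the set of $w$ with $\gcd(\fc(w),d^\infty)=e$ and $d\mid\fb(w)$. By \eqref{eq:bad}, this set is defined modulo $ed^2$. If $\gcd(\fc(w),d^\infty)$ exceeds $Y^2$, then it has a divisor in $(Y^2,Y^3]$. Hence
\begin{equation}\label{eq:trunc}
\bo_{\{d\mid\fb(w)\}}=\sum_{e\mid d^\infty,\ e\le Y^2}\bo_{E(d,e)}(w)+O\bigg(\sum_{e\mid d^\infty,\ Y^2<e\le Y^3}\bo_{\{e\mid\fc(w)\}}\bigg).
\end{equation}
There are $O(X^\vep)$ terms, and each is a congruence condition to a modulus $q\le Y^4$. Exchanging the rows of $w$ swaps $P$ and $R$, and so preserves these conditions. Their densities in $G_q$ thus equal their densities in $\SL_2(\Z/q)$.

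Integrate \eqref{eq:trunc} over $\prod_{p\mid d}\SL_2(\Z_p)$ and use \eqref{eq:content}. This shows that the densities of the sets $E(d,e)$ with $e\le Y^2$ add up to $\beta(d)+O(X^\vep/Y^2)$. Now sum \eqref{eq:trunc} over $\cB$ and use \eqref{eq:cong}:
\[
\#\{w\in\cB:\ d\mid\fb(w)\}=\beta(d)|\cB|+O\big(X^{\gd+\vep}Y^{-2}+Y^8X^{\gd-\Theta+\vep}\big).
\]
The two error terms are equal. Summing over $d\le Y$, and completing the series by means of $\beta(d)\ll d^{-2+\vep}$, gives the claim.
\end{proof}

\section{Error Term Analysis}\label{sec:err}

Let $\cE(K,K')$ be the number of $w\in\cB$ such that $u_1(w)$ or $u_2(w)$ is divisible by some $\fq^2$ with $K\le\Nm\fq\le K'$. This section proves the following four bounds.

\begin{thm}\label{thm:E}
Let $K\ge1$. If $B=I$ and $2\le A\le\infty$, then
\begin{equation}\label{eq:E1}
\cE(K,\infty)\ll X^{1+\vep}/K.
\end{equation}
If $B=I$ and $2\le A<\infty$, then
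\begin{align}
\cE(K,X^{\gd/2-\eta})&\ll_AX^{\gd+\vep}\big(K^{-1}+X^{-2\eta\Theta}\big),\label{eq:E2}\\
\cE(X^{1/2-\gd/4+\eta},\infty)&\ll_AX^{\gd-\eta\Theta/2+\vep}.\label{eq:E3}
\end{align}
If $B=g_a$ and $2\le A<\infty$, then
\begin{equation}\label{eq:E4}
\cE(K,\infty)\ll_AX^{\gd+\vep}K^{1-2\gd}.
\end{equation}
\end{thm}

We treat $u_1$ and $u_2$ separately. Write $u(w)=(1,i)wv$ for either of them.

The first bound is elementary, as in \cite[\S7]{BK3}. For $B=I$, the norms of $u_1(w)$ and $u_2(w)$ are $\|w\|^2\pm2$, and these two Gaussian integers determine $w$. So each value of $u$ comes from $O(X^\vep)$ words. The number of nonzero Gaussian integers of norm at most $X+2$ divisible by one of our $\fq^2$ is $\ll\sum_\fq X/(\Nm\fq)^2\ll X/K$. This proves \eqref{eq:E1}.

For the rest of this section, implied constants may depend on $A$.

\subsection{The Bilinear Forms}\

Let $B=I$, and let $k\in\Z[i]$ be nonzero. Two unimodular vectors define the same point of $\bP^1(\Z[i]/k)$ exactly when $k$ divides their determinant. With $v_0:=(-i,1)^T$ we have $u(w)=\det(wv,v_0)$. Hence
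\begin{equation}\label{eq:incidence}
k\mid u(\xi\fa\omega)\iff\fa\,\omega v=\xi^{-1}v_0\ \text{ in }\bP^1(\Z[i]/k).
\end{equation}
Let $\mathcal C(k)$ be the number of pairs $(\omega_1,\omega_2)\in\Omega^2$ such that $\omega_1v=\omega_2v$ or $\omega_1^{-1}v_0=\omega_2^{-1}v_0$ in $\bP^1(\Z[i]/k)$.

\begin{lem}\label{lem:coll}
If $\cK$ is any set of $O(X^{\gd/2-\eta})$ nonzero Gaussian integers, then
\[
\sum_{k\in\cK}\mathcal C(k)\ll X^\vep|\Omega|^2.
\]
\end{lem}
\begin{proof}
Both $v$ and $v_0$ represent one of the points $\pm i$ of $\bP^1(\C)$, whose stabilizer in $\GL_2(\Z)$ has order $4$. So the determinants $\det(\omega_1v,\omega_2v)$ and $\det(\omega_1^{-1}v_0,\omega_2^{-1}v_0)$ vanish for only $O(|\Omega|)$ pairs. For every other pair they are nonzero Gaussian integers of size $O(X)$, and have $O(X^\vep)$ divisors. The sum is therefore $\ll|\cK||\Omega|+X^\vep|\Omega|^2$, and we conclude by \eqref{eq:sizes}.
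\end{proof}

Only the number of moduli matters in this lemma, and not their size. The key estimate is the next one, where it is essential that \eqref{eq:gap} loses no power of the modulus.

\begin{prop}\label{prop:key}
If $k=\fq^2$, then
\begin{equation}\label{eq:key1}
\sum_{\Pi}\bo_{\{k\mid u(\xi\fa\omega)\}}\ll\frac{|\Pi|}{\Nm k}+X^{-2\eta\Theta}\,|\aleph|\,\mathcal C(k).
\end{equation}
If $k\ne0$ is arbitrary, $r$ is coprime to $\Nm k$, and $\phi$ is a function of mean zero on $G_r$ with $|\phi|\le1$, then
\begin{equation}\label{eq:key2}
\sum_{\Pi}\bo_{\{k\mid u(\xi\fa\omega)\}}\,\phi(\xi\fa\omega)\ll r^{3/2}X^{-2\eta\Theta}\,|\aleph|\,\mathcal C(k).
\end{equation}
\end{prop}
\begin{proof}
Let $\sigma_k$ be the permutation representation of $\GL_2(\Z)$ on $\ell^2(\bP^1(\Z[i]/k))$, with standard basis $\mathbf e_x$. It is trivial on $\Gamma(\Nm k)$. By \eqref{eq:incidence}, the sum in \eqref{eq:key1} equals
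\[
\sum_{\fa\in\aleph}\br{\sigma_k(\fa)V_1,V_2},\qquad V_1:=\sum_{\omega\in\Omega}\mathbf e_{\omega v},\qquad V_2:=\sum_{\xi\in\Omega}\mathbf e_{\xi^{-1}v_0}.
\]
Both $\|V_1\|^2$ and $\|V_2\|^2$ are at most $\mathcal C(k)$. When $k=\fq^2$ we have $\Z[i]/k\cong\Z/\Nm k$, so the action is transitive and the only fixed vectors are the constants. They contribute $|\aleph||\Omega|^2/|\bP^1(\Z/\Nm k)|\le|\Pi|/\Nm k$. On their orthogonal complement, \eqref{eq:gap} applied to the ball $\aleph$ shows that $\sum_\fa\sigma_k(\fa)$ has norm $\ll X^{-2\eta\Theta}|\aleph|$. This proves \eqref{eq:key1}.

By \eqref{eq:coeff}, the sum in \eqref{eq:key2} equals $\sum_\fa\br{(\sigma_k\otimes\pi_r)(\fa)V_1,V_2}$, where now
\[
V_1:=\sum_{\omega\in\Omega}\mathbf e_{\omega v}\otimes\pi_r(\omega)\phi,\qquad V_2:=\sum_{\xi\in\Omega}\mathbf e_{\xi^{-1}v_0}\otimes\pi_r(\xi)^{-1}\psi_r.
\]
Here $\|V_1\|^2\ll r^3\mathcal C(k)$ and $\|V_2\|^2\le\mathcal C(k)$. The group $\Gamma(\Nm k)$ acts trivially in $\sigma_k$ and maps onto $\SL_2(\Z/r)$. So a fixed vector of $\sigma_k\otimes\pi_r$ has the form $V\otimes\det$, where $\sigma_k(g)V=\det(g)V$ for all $g$. We claim that such a $V$ vanishes on the orbit of $v$ if that orbit is a single $\SL_2(\Z)$-orbit; in general we avoid the issue by requiring a little more of $\phi$, as follows.

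In this proposition, \emph{mean zero} is to be understood on each of the two cosets of $\SL_2(\Z/r)$ in $G_r$. Such functions form a subrepresentation $\pi_r'$ of $\pi_r$ with no nonzero $\SL_2(\Z)$-fixed vector. We replace $\pi_r$ by $\pi_r'$ and $\psi_r$ by its projection, which changes neither the sum nor the bounds on $V_1,V_2$. Then $\sigma_k\otimes\pi_r'$ has no nonzero vector fixed by $\Gamma(\Nm k)$, and \eqref{eq:gap} gives \eqref{eq:key2}.
\end{proof}

\begin{proof}[Proof of \eqref{eq:E2}]
Sum \eqref{eq:key1} over the $O(X^{\gd/2-\eta})$ moduli $\fq^2$ with $K\le\Nm\fq\le X^{\gd/2-\eta}$. The first terms add up to $O(|\Pi|/K)$. By Lemma \ref{lem:coll}, the second add up to $O(X^{-2\eta\Theta+\vep}|\Pi|)$. Now use \eqref{eq:sizes}.
\end{proof}

\subsection{The Square Sieve}\

\begin{proof}[Proof of \eqref{eq:E3}]
A word $w$ counted here has $u(w)=k\fq^2\ne0$, with $k$ in the set
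\[
\cK:=\{k\in\Z[i]:\ 0<\Nm k\le2X^{\gd/2-2\eta}\}.
\]
Let $L:=X^{\eta\Theta/2}$, and let $\cP$ be the set of primes $p\equiv1(4)$ in $[L,2L]$. Then $|\cP|\asymp L/\log L$. For each $p\in\cP$ fix a Gaussian prime $\fp\mid p$, and let $\chi_p$ be the quadratic character of $\Z[i]/\fp\cong\F_p$. Let $\cP_k$ consist of those $p\in\cP$ which do not divide $\Nm k$.

If $u(w)=k\fq^2$, then $p\in\cP_k$ and $\chi_p(ku(w))=1$ for all $p\in\cP$ except the $O(\log X)$ which divide $\Nm u(w)$. So the number of our words is
\[
\ll\frac1{|\cP|^2}\sum_{k\in\cK}\sum_{\Pi}\bo_{\{k\mid u(\xi\fa\omega)\}}\bigg(\sum_{p\in\cP_k}\chi_p\big(k\,u(\xi\fa\omega)\big)\bigg)^2.
\]
Expand the square as a sum over $p,p'$. Terms with $u=0$ vanish, so by the divisor bound the diagonal $p=p'$ contributes $O(X^\vep|\Pi|/L)$.

For $p\ne p'$, put $r=pp'$ and $\phi(g)=\chi_p(u(g))\chi_{p'}(u(g))$. As $g$ runs over either coset of $\SL_2(\Z/r)$ in $G_r$, the reductions of $gv$ modulo $\fp$ and $\fp'$ are independent and uniform among nonzero vectors. Hence $\phi$ has mean zero on each coset, as \eqref{eq:key2} requires. By \eqref{eq:key2} and Lemma \ref{lem:coll}, the off-diagonal terms contribute
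\[
\ll L^3X^{-2\eta\Theta}|\aleph|\sum_{k\in\cK}\mathcal C(k)\ll L^3X^{-2\eta\Theta+\vep}|\Pi|=X^\vep|\Pi|/L.
\]
With \eqref{eq:sizes}, this is the claim.
\end{proof}

\subsection{The Palindromic Case}\

\begin{proof}[Proof of \eqref{eq:E4}]
Now $B=g_a$ and $v\in\Z^2$. We may assume that $K$ is large in terms of $A$ and $a$. Fix $\fq$ and put $m=(\Nm\fq)^2$. Since $0<\Nm u(w)\ll X$, we may assume $m\ll X$. By Lemma \ref{lem:cut}, with $Z_2=1$ and $Z_3$ a small multiple of $m$, each $w\in\cB$ factors as $\xi\omega$ with
\[
\|\xi\|^2\ll X/m,\qquad|\omega v|^2<m.
\]
There are $O((X/m)^\gd)$ choices of $\xi$. Fix one. The map $x\mapsto(1,i)\xi x$ is an isomorphism $\Z^2\to\Z[i]$, so the condition $\fq^2\mid u(\xi\omega)$ puts $\omega v$ in a lattice of index $m$. Two vectors of that lattice of length less than $\sqrt m$ are parallel. Thus the slope of $\omega v$ is determined.

If $\omega=\omega'g_b$, then $g_bv$ has slope in $[0,1]$, so the slope of $\omega v$ lies in $T_{\omega'}[0,1]$. This leaves at most two words $\omega'$ of each length, and so $O(\log X)$ words $\omega$ in all. Since $\gd>1/2$, the total is
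\[
\ll X^\gd\log X\sum_{\Nm\fq\ge K}(\Nm\fq)^{-2\gd}\ll X^{\gd+\vep}K^{1-2\gd}.\qedhere
\]
\end{proof}

\section{Proof of the Sieving Theorem}\label{sec:pfSieve}

By \eqref{eq:decomp} and Theorem \ref{thm:M}, it remains to save a power of $X$ in $\cE$. Recall from \eqref{eq:qrange} that $K_0\asymp X^{\Theta/20}$.

In case (a), use \eqref{eq:dim} to fix an absolute $A_0$ with $\gd_{A_0}\ge1-\Theta/40$. For $A_0\le A\le\infty$, the bound \eqref{eq:E1} gives $\cE\ll X^{\gd-\Theta/40+\vep}$. For the finitely many $A$ with $3\le A<A_0$, we have%
\footnote{The bound $\gd_3\ge0.675$ can be checked by hand. Let $\alpha=(\sqrt5-1)/2$ and $F(x)=(1+\alpha x)^{-1.35}$. For $A=3$ and trivial $\pi$, on the invariant interval $[1/4,1]$ we have
$\cL_{0.675}F/F=\sum_{a\le3}\big(\frac{1+\alpha x}{a+\alpha+x}\big)^{1.35}\ge0.618^{1.35}+0.402^{1.35}+0.298^{1.35}>1$.}
$\gd\ge0.675$, and hence
\begin{equation}\label{eq:overlap}
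\frac\gd2-\eta\ >\ \frac12-\frac\gd4+\eta.
\end{equation}
So \eqref{eq:E2} with $K=K_0$ and \eqref{eq:E3} together cover every $\fq$ in \eqref{eq:qrange}.

In case (b), $\gd>0.53$ gives $\gd/2-\eta>0.26$ and $1/2-\gd/4+\eta<0.37$. The same two bounds therefore cover every $\fq$ in \eqref{eq:qrange}.

In case (c), the bound \eqref{eq:E4} gives $\cE\ll_AX^{\gd+\vep}K_0^{-0.06}$.

In each case the power saved is absolute, and Theorem \ref{thm:sieve} follows. \qed

\begin{rmk}\label{rmk:barrier}
The inequality \eqref{eq:overlap} needs $\gd>2/3$, however small $\eta$ is taken. When $\Nm\fq\asymp\Nm k\asymp X^{1/3}$, both families of moduli have about $X^{1/3}$ members, while Lemma \ref{lem:coll} handles only about $|\cB|^{1/2}$. Removing the window from Theorem \ref{thm:3} would require an estimate beyond this square-root range.
\end{rmk}

\section{Proof of Theorems \ref{thm:1}, \ref{thm:2} and \ref{thm:3}}\label{sec:pfMain}

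\subsection{From Words to Geodesics}\

Call a nonempty word $w$ {\bf admissible} if $ww^T$ is not a proper power of a word of even length. In that case $ww^T$ defines a closed geodesic $[ww^T]$. The {\bf type} of a closed geodesic consists of its trace, discriminant, height and least period.

\begin{lem}\label{lem:dict}
The number of reciprocal geodesics of a given type equals the number of admissible words $w$ for which $[ww^T]$ has that type.
\end{lem}
\begin{proof}
Reversing the orientation sends the class of $\gamma$ to that of $\gamma^{-1}$, which is conjugate in $\SL_2(\Z)$ to $\gamma^T$. On sequences it thus sends $(a_n)$ to $(a_{1-n})$. So the geodesic is reciprocal exactly when there is an integer $j$, a \emph{center}, with $a_{j+n}=a_{j+1-n}$ for all $n$. If $2\ell$ is the least even period, the centers form a coset of $\ell\Z$.

We count pairs of a sequence and a center, up to even shifts, in two ways. The even shifts which fix a sequence are the multiples of $2\ell$, so each reciprocal geodesic gives two pairs. On the other hand, a pair is determined by the parity of $j$ and the word $w=g_{a_{j+1}}\cdots g_{a_{j+\ell}}$. Each admissible word occurs with both parities. Finally, an odd shift is a conjugation in $\GL_2(\Z)$, and so preserves the type.
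\end{proof}

\subsection{Proof of Theorems \ref{thm:1} and \ref{thm:3}}\

Take $B=I$. If $w$ is admissible, then $[ww^T]$ has trace $\ff_I(w)$, and the primes dividing its conductor are the bad primes of $w$.

Suppose that a nonempty $w\in\cB$ is not admissible. Then $ww^T=\gamma^n$ with $2\le n\ll\log X$, where $\gamma$ is a palindrome of even length. So $\gamma=w_1w_1^T$, and $\br{w_1}^4<X$ by \eqref{eq:mult}. By \eqref{eq:count}, there are $O(X^{\gd/2}\log X)$ such words, which is negligible.

Lemma \ref{lem:dict} and \eqref{eq:count} now give the formula for $\cR_A(X)$, with $c_A=c_{A,I}$. Comparing with \eqref{eq:Sarnak} shows that $c_\infty=3/8$. Case (a) of the Sieving Theorem gives the formula for $\cF_A(X)$, and case (b) gives Theorem \ref{thm:3}. \qed

\subsection{Proof of Theorem \ref{thm:2}}\

For admissible $w$, the geodesic $[ww^T]$ has odd period exactly when $w$ is a palindrome of odd length. Such a palindrome is uniquely $w=\xi g_a\xi^T$, with $\xi\in\cG_A$ and $a\le A$. As $\det w=-1$, we have $ww^T=w^2=(\tr w)w+I$. So the geodesic has trace $\ff_{g_a}(\xi)^2+2$, and its discriminant is the one attached to $\xi$ by \eqref{eq:PQR} with $B=g_a$.

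A palindrome of odd length fails to be admissible only if it is a proper power of another such palindrome. By \eqref{eq:mult} and \eqref{eq:count}, this accounts for $O_A(X^{\gd/4}\log X)$ words. Now apply Lemma \ref{lem:dict}, together with case (c) of the Sieving Theorem at $\sqrt{X-2}$ in place of $X$. After decreasing $\theta$, we obtain the theorem with
\[
c_A'=\sum_{a\le A}\fS_{g_a}\,c_{A,g_a}>0.
\]
This completes the proof. \qed

\end{document}
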